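\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lu}{\underline{u}}
\newcommand{\hth}{\hat{\theta}}
\newcommand{\conv}{\operatorname{Conv}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Constant $\sigma_k$ curvature and bounded principal curvatures]
{Entire spacelike constant $\sigma_k$ curvature hypersurfaces with bounded principal curvatures}
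\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for all $2\leq k\leq n$, which boundary data $q$ at infinity are attained by convex entire spacelike hypersurfaces in $\R^{n,1}$ of constant $\s_k$ curvature with bounded principal curvatures. Such a hypersurface exists for some value of the curvature if and only if an explicit width $w_k(q)$ is finite. It then exists for all small values, and for all values when $k=2$. For constant Gauss curvature, the condition says that $q$ is a Zygmund function. For the cone over a closed set $\F\subset\dS^{n-1}$, it says that no face of $\conv(\F)$ of dimension less than $k$ meets the open unit ball. The main tool is a curvature estimate that holds on every convex entire solution, with a constant independent of the data: the principal curvatures are bounded by a negative power of the cosmological time.
\end{abstract}

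\maketitle

\section{Introduction}
Throughout, $\R^{n,1}$ with $n\geq2$ stands for $\R^{n+1}$ equipped with the Lorentzian product
\[\la X,Y\ra=\sum_{i=1}^n x_iy_i-x_{n+1}y_{n+1}.\]
An entire spacelike hypersurface is a graph $\M_u=\{(x,u(x))\mid x\in\R^n\}$ with $|Du|<1$. We write $\ka_1\geq\cdots\geq\ka_n$ for its principal curvatures and $\s_k$ for the $k$-th elementary symmetric polynomial. Our subject is the equation
\be\label{main}
\s_k(\ka[\M_u])=\binom{n}{k}t^{-k},
\ee
where $t>0$ is a constant. The hyperboloid of radius $t$ satisfies it. By a \emph{solution} we always mean a smooth, convex, entire, spacelike one.

The behavior of $u$ at infinity is recorded by the upper semicontinuous function
\[q_u(\theta)=\lim_{r\to\infty}\big(u(r\theta)-r\big)\in\R\cup\{-\infty\},\qquad\theta\in\dS^{n-1}.\]
We call \emph{boundary data} any upper semicontinuous $q:\dS^{n-1}\to\R\cup\{-\infty\}$ that is finite at two points or more. In the language of \cite{CT,WX2}, the closure $\F$ of $\{q>-\infty\}$ is the set of lightlike directions and $q|_\F$ is the perturbation.

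For $k=1$, solutions were constructed by Treibergs \cite{Tre} and Choi--Treibergs \cite{CT}, and were classified by Bonsante--Seppi--Smillie \cite{BSS2}. By the estimate of Cheng--Yau \cite{CY}, all of them have bounded principal curvatures, and hence are complete.

For $k\geq2$ both properties can fail. Solutions with bounded principal curvatures and data in $C^2(\dS^{n-1})$ were obtained by Li \cite{Li} for $k=n$, by Ren--Wang--Xiao \cite{RWX} for $k=n-1$, and by Wang--Xiao \cite{WX1} for all $k$. More general data were treated by Guan--Jian--Schoen \cite{GJS} and Bayard--Schn\"urer \cite{BSc} for $k=n$, by Wang--Xiao \cite{WX1,WX2} for all $k$, and by Bonsante--Seppi--Smillie \cite{BSS1} for $k=n=2$. Bayard--Seppi \cite{BaS} found admissible solutions for $k=2$ in all dimensions. These more general constructions do not give a global curvature bound.

This leads to the following question: exactly which data belong to solutions with bounded principal curvatures?

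For $k=n=2$, Bonsante--Seppi \cite{BS} proved that the answer is the Zygmund class. For $k=n$ and data invariant under a cocompact group, Bonsante--Fillastre \cite{BF} showed that smooth solutions exist when the curvature is small, but not always otherwise. To our knowledge, no characterization was known for any $n\geq3$ and $k\geq2$.

\subsection{Main results}
To boundary data $q$ we associate
\[V_q(x)=\max_{\theta\in\dS^{n-1}}\big(x\cdot\theta+q(\theta)\big),\qquad \D_q=\{x_{n+1}>V_q(x)\}.\]
The convex set $\D_q$ is the domain of dependence of every solution with data $q$. Take a spacelike support hyperplane of $\D_q$, allowing the contact to occur at infinity, and translate it by its future unit normal. We call the intersection of the translated hyperplane with $\D_q$ a \emph{slice}. In Lorentz coordinates where the support hyperplane is $\{x_{n+1}=0\}$, we have $\inf V_q=0$ and the slice is $\{V_q<1\}\subset\R^n$. The \emph{$k$-th width} of $q$ is
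\[w_k(q)=\inf\big\{R\mid \text{every slice lies in a cylinder congruent to }B_R^k\times\R^{n-k}\big\},\]
with $\inf\emptyset=\infty$. It is finite if and only if the slices do not contain arbitrarily large discs of dimension $n-k+1$ (Lemma \ref{john}).

\begin{theo}\label{thm1}
Let $2\leq k\leq n$ and let $q$ be boundary data. There is $t_*=t_*(q,k)\in[0,\infty]$ such that \eqref{main} has a solution with data $q$ and bounded principal curvatures if and only if $t>t_*$. For $t>t_*$ this is the only solution with data $q$, it is complete, and $\sup\ka_1\geq 1/(t-t_*)$. Moreover:

(1) $t_*<\infty$ if and only if $w_k(q)<\infty$, and $t_*\leq n\,w_k(q)^2$.

(2) If $k=2$ and $w_2(q)<\infty$, then $t_*=0$.

(3) For every $3\leq k\leq n$ there are data with $0<t_*<\infty$.
\end{theo}

For constant scalar curvature, the answer therefore does not depend on $t$. For $k\geq3$ a threshold is unavoidable. We do not have a closed formula for its value.

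Theorem \ref{thm1} rests on a version of the Cheng--Yau estimate for $\s_k$. For a future causal vector $Y$ put $|Y|=\sqrt{-\la Y,Y\ra}$. The \emph{cosmological time} of $X\in\overline{\D_q}$ is
\[T(X)=\sup\big\{|X-P|\ \big|\ P\in\overline{\D_q},\ X-P\text{ is future causal}\big\}.\]

\begin{theo}\label{thm2}
Let $2\leq k\leq n$ and $\beta>k-1$. There is $C=C(n,k,\beta)$ such that every solution of \eqref{main} satisfies
\[\ka_1(X)\leq C\,t^{\beta-1}\,T(X)^{-\beta}\qquad\text{for all }X\in\M_u.\]
Conversely, $\inf_{\M_u}T\geq1/\sup_{\M_u}\ka_1$. In particular, a solution has bounded principal curvatures if and only if $\inf_{\M_u}T>0$.
\end{theo}

The widths also decide how many principal curvatures stay away from zero. We say that $q$ is \emph{Zygmund} if it is finite and continuous, and $\tilde q(x)=q(x/|x|)$ satisfies
\[|\tilde q(x+y)+\tilde q(x-y)-2\tilde q(x)|\leq C|y|\qquad\text{for }|x|=1,\ |y|\leq\tfrac12.\]

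\begin{theo}\label{thm3}
(1) Let $1\leq k\leq n$, and let $u$ be a solution with data $q$ and bounded principal curvatures. For each $1\leq j\leq n$, we have $\inf\ka_j>0$ if and only if $w_j(q)<\infty$.

(2) $w_n(q)<\infty$ if and only if $q$ is Zygmund.
\end{theo}

Thus the data of constant Gauss curvature hypersurfaces with bounded principal curvatures are exactly the Zygmund functions, in every dimension. The case $k=1$ shows that the harmonic Gauss map of a CMC solution is a bi-Lipschitz diffeomorphism onto $\Hy^n$ exactly when $q$ is Zygmund.

When the perturbation vanishes, as in \cite{BSc,WX1}, the criterion involves $\F$ alone.

\begin{coro}\label{cor4}
Let $2\leq k\leq n$ and $t>0$. Let $\F\subset\dS^{n-1}$ be closed with at least two points, and let $q=0$ on $\F$ and $q=-\infty$ elsewhere. A solution with data $q$ and bounded principal curvatures exists if and only if every face of $\conv(\F)$ that meets the open unit ball has dimension at least $k$.
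\end{coro}

Here $\conv(\F)$ counts as a face of itself. For $k=n$ the condition leaves only $\F=\dS^{n-1}$. For $k=n-1$ it says that $\F$ is the complement of a union of disjoint round open balls. For instance, the cone over an Apollonian gasket in $\dS^2$ is the asymptotic cone of a complete hypersurface of $\R^{3,1}$ with constant scalar curvature and bounded principal curvatures.

\subsection{Relation to the methods of \cite{WX1,WX2}}
\subsubsection{The earlier approach}
In \cite{WX1,WX2}, approximate solutions are trapped between barriers adapted to $\F$ and $q$. A spacelike cutoff function gives local gradient bounds, and local curvature bounds come after these. The constants depend on the compact set, so they give no information at infinity.

\subsubsection{What is different here}
We use the Lorentz invariant cutoff $\eta=\la P-X,\nu\ra$, where $\nu$ is the future unit normal and $P\in\D_q$. It is positive on the part of $\M_u$ that is visible from $P$. The linearized operator applied to $\eta$ produces a positive term, and this term absorbs the negative term in the Lorentzian Simons identity. No gradient bound enters the resulting estimate. The barriers then have a single task, which is to keep $T$ away from zero.

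Several ingredients have precedents. Up to a positive factor, $\eta$ is Pogorelov's cutoff for the Legendre transform; compare \cite{LT}. Lemma \ref{alg} is a concavity inequality of the kind found by Guan--Ren--Wang \cite{GRW}, Lu \cite{Lu} and Zhang \cite{Zh}, and we prove the form that we need. Flat pieces of dimension $n-k+1$ play a similar role in Mooney's work \cite{Mo} on $k=2$. The barriers of Subsection \ref{tri} come from \cite{BSS1,BaS}. The example in Subsection \ref{exa} is of Pogorelov type, as is the one in \cite{BF}.

\subsection{Outline}
Section \ref{prop} collects basic properties of solutions. Theorem \ref{thm2} is proved in Section \ref{est}. In Section \ref{seq} we approximate arbitrary data by smooth data, and in Section \ref{bar} we construct the barriers. Section \ref{wid} studies the widths and proves Theorem \ref{thm3}. In Section \ref{uni} we prove uniqueness and finish the proofs of Theorem \ref{thm1} and Corollary \ref{cor4}.

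\section{The properties of entire solutions}\label{prop}
In this section $1\leq k\leq n$. We abbreviate $\s_k(\ka[\M_u])$ to $\s_k[u]$, and we put $\hth=(\theta,1)$. A \emph{frame} is a system of coordinates obtained from the standard one by an isometry preserving the time orientation.

If $u$ is $1$-Lipschitz, then $u(r\theta)-r$ is nonincreasing in $r$, and $u(r\theta)\leq u(x)+r-x\cdot\theta+o(1)$ for each $x$. Hence
\be\label{data}
q_u(\theta)=\inf_x\big(u(x)-x\cdot\theta\big)=-\sup_{X\in\M_u}\la X,\hth\ra.
\ee
The last expression extends homogeneously to the light cone. So a change of frame preserves inequalities between data, as well as their finiteness and continuity. Upper semicontinuity of $q$ gives $q_{V_q}=q$. If $u$ is spacelike, the infimum in \eqref{data} is not attained, and so $u>V_{q_u}$.

The first lemma is standard; see \cite{Bon}.

\begin{lemm}\label{time}
Let $q$ be boundary data. The supremum defining $T$ is attained. The function $T$ is upper semicontinuous on $\overline{\D_q}$, nondecreasing towards the future, and positive exactly on $\D_q$. For $X\in\D_q$ there is a frame in which $\inf V_q=0$ and $X=(0,T(X))$.
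\end{lemm}
\begin{proof}
The average of two of the functions $x\cdot\theta+q(\theta)$ is a spacelike affine function below $V_q$. So the causal past of a compact set meets $\overline{\D_q}$ in a compact set. This gives attainment and semicontinuity. Monotonicity is the reverse triangle inequality. Positivity holds because $\D_q$ is open and contains the timelike future of its closure.

Let $P$ realize $T(X)>0$. The open convex sets $\D_q$ and $\{X-Y\mid Y\text{ future timelike},\ |Y|>T(X)\}$ are disjoint, and both have $P$ in their closure. The second has smooth boundary at $P$, with normal $X-P$. Hence $P+(X-P)^\perp$ supports $\D_q$, which gives the frame.
\end{proof}

\begin{lemm}\label{comp}
Let $u,v$ be smooth, convex, entire and spacelike, with $\s_k[v]\geq c\geq\s_k[u]$ for a constant $c>0$. If $q_u$ is finite and continuous and $q_v\leq q_u$, then $v\leq u$.
\end{lemm}
\begin{proof}
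Replace $v$ by $\lambda v(x/\lambda)-\e$, where $\e>0$ and $\lambda<1$ is close to $1$. We may thus assume $\s_k[v]>c$ and $q_v<q_u$. The open sets $\{\theta\mid v(r\theta)-r<q_u(\theta)\}$ increase with $r$ and cover the sphere. Since $u(r\theta)\geq r+q_u(\theta)$, we get $v<u$ outside a large ball. At a positive maximum of $v-u$ we would have $Dv=Du$ and $0\leq D^2v\leq D^2u$, and so $\s_k[v]\leq\s_k[u]$. This is a contradiction.
\end{proof}

\begin{lemm}\label{height}
Let $u$ be a solution and $q=q_u$. Then $q$ is boundary data, $V_q<u\leq V_q+t$, and
\be\label{eta}
\la P-X,\nu(X)\ra\leq t\qquad\text{for all }P\in\overline{\D_q},\ X\in\M_u.
\ee
In particular $T\leq t$ on $\M_u$.
\end{lemm}
\begin{proof}
Let $P=(p,p_{n+1})$ satisfy $p_{n+1}\geq V_q(p)$. The hyperboloid $P+t\Hy^n$ has the continuous data $p_{n+1}-p\cdot\theta\geq q(\theta)$. By Lemma \ref{comp} it lies on or above $\M_u$, which gives $u\leq V_q+t$. In particular $q\not\equiv-\infty$. If $q$ were finite at only one point, then $u-V_q$ would be bounded and convex, hence constant, and $u$ would not be spacelike.

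The point $P+t\nu(X)$ lies on or above $\M_u$, hence on or above the tangent plane at $X$. This is \eqref{eta}. Finally, $\la P-X,\nu\ra\geq|X-P|$ whenever $X-P$ is future causal.
\end{proof}

\begin{lemm}\label{roll}
Let $u$ be a solution with data $q$ and $\ka_1\leq\Lambda$. Then $\M_u$ is complete, and $X-\Lambda^{-1}\nu(X)\in\overline{\D_q}$ for all $X\in\M_u$. In particular $T\geq1/\Lambda$ on $\M_u$.
\end{lemm}
\begin{proof}
Along a unit speed curve, $|\dot\nu_{n+1}|\leq\Lambda\nu_{n+1}$ and $|\dot x|\leq\nu_{n+1}$. So curves of finite length stay in compact sets, and $\M_u$ is complete.

Fix $\theta$ with $q(\theta)>-\infty$, and consider the positive functions $f=-\la X,\hth\ra-q(\theta)$ and $g=-\la\nu,\hth\ra$ on $\M_u$. Since $\hth$ is null, $|\nabla f|=g$. Also $\nabla g$ is the image of $\nabla f$ under the shape operator. Along the flow of $-\nabla f/|\nabla f|$ we therefore have $\dot f=-g$ and $\dot g\geq-\Lambda g$. The flow exists for all time, so
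\[f(0)\geq\int_0^\infty g\,ds\geq g(0)/\Lambda.\]
This says that $-\la X-\Lambda^{-1}\nu,\hth\ra\geq q(\theta)$, for every such $\theta$.
\end{proof}

\begin{lemm}\label{cpt}
Let $u_i\geq0$ be solutions of \eqref{main} with the same $t$, with $\ka_1\leq\Lambda$, and with $u_i(0)$ bounded. Then a subsequence converges smoothly on compact sets to a solution.
\end{lemm}
\begin{proof}
By Lemma \ref{height}, the domain of dependence of $\M_{u_i}$ lies in $\{x_{n+1}\geq-t\}$. Lemma \ref{roll} then gives $\nu_{n+1}\leq\Lambda(u_i+t)$. So on compact sets $|Du_i|$ stays away from $1$ and $D^2u_i$ is bounded. The principal curvatures remain in a compact subset of the G{\aa}rding cone $\Gamma_k$, where $\s_k^{1/k}$ is concave and uniformly elliptic. The Evans--Krylov and Schauder estimates complete the proof.
\end{proof}

\section{Curvature estimates}\label{est}
Fix $2\leq k\leq n$ and $\beta>k-1$. We write $\s_k(\ka|i)$ for $\s_k$ with $\ka_i$ omitted. We put $\s_k^{ii}=\s_{k-1}(\ka|i)$, and $\s_k^{pp,qq}=\s_{k-2}(\ka|pq)$ for $p\neq q$.

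\subsection{A concavity inequality}
\begin{lemm}\label{alg}
There is $\e_0=\e_0(n,k,\beta)>0$ with the following property. Let $\ka_1\geq\cdots\geq\ka_n\geq0$ and $0<\ka_k\leq\e_0\ka_1$. Then
\be\label{alg1}
(\beta+1)\sum_i\s_k^{ii}\ka_i^2-k\s_k\ka_1\geq\tfrac12(\beta+1-k)\s_k\ka_1.
\ee
Moreover, every $\xi\in\R^n$ with $\sum_i\s_k^{ii}\xi_i=0$ satisfies
\be\label{alg2}
-\sum_{p\neq q}\s_k^{pp,qq}\xi_p\xi_q+\frac{2}{\ka_1}\sum_{p>1}\s_k^{pp}\xi_p^2\geq\Big(1+\frac1\beta\Big)\frac{\s_k^{11}\xi_1^2}{\ka_1}.
\ee
\end{lemm}
\begin{proof}
Let $A=\s_{k-1}(\ka|1)>0$, $B=\s_k(\ka|1)$ and $Q=\ka_1+B/A$, so that $\s_k=AQ$ and $\s_k^{11}=A$. Subscripts on $A,B,Q$ denote partial derivatives. A square-free monomial of degree at least $k-1$ in $\ka_2,\dots,\ka_n$ contains a factor $\ka_j$ with $j\geq k$. Hence
\[B\leq n\ka_kA,\qquad B_p\leq n\ka_kA_p\quad(p>1).\]
In particular $\ka_1\leq Q\leq(1+n\e_0)\ka_1$. Therefore $\sum\s_k^{ii}\ka_i^2\geq A\ka_1^2\geq\s_k\ka_1/(1+n\e_0)$, and \eqref{alg1} follows for small $\e_0$.

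Let a dot denote differentiation in the direction $\xi$. The functions $A^{1/(k-1)}$ and $Q$ are concave on the positive cone \cite{ML}. The resulting differential inequalities extend to our $\ka$ by continuity. Since $\dot\s_k=0$, we have $\dot A/A=-\dot Q/Q$, and so
\be\label{alg3}
-\frac{\ddot\s_k}{\s_k}=-(\log A)^{\cdot\cdot}-(\log Q)^{\cdot\cdot}\geq\frac{1}{k-1}\frac{\dot A^2}{A^2}+\frac{\dot Q^2}{Q^2}=\frac{k}{k-1}\frac{\dot Q^2}{Q^2}.
\ee

Write $\dot Q=\xi_1+E$ with $E=\sum_{p>1}Q_p\xi_p$. By Newton's inequality $0\leq Q_p\leq B_p/A\leq1$. Since $\s_k^{pp}\geq A_pQ$, it follows that
\[Q_p^2\leq\frac{B_p}{A}\leq n\ka_k\frac{A_p}{A}\leq n\ka_k\frac{\s_k^{pp}}{\s_k},\qquad E^2\leq\frac{n^2\ka_k}{\s_k}\sum_{p>1}\s_k^{pp}\xi_p^2.\]
Choose $\delta>0$ with $(1+1/\beta)(1+\delta)<k/(k-1)$, and use $\xi_1^2\leq(1+\delta)\dot Q^2+(1+1/\delta)E^2$. The right side of \eqref{alg2} is then at most
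\[\Big(1+\frac1\beta\Big)\bigg[(1+\delta)(1+n\e_0)\s_k\frac{\dot Q^2}{Q^2}+\Big(1+\frac1\delta\Big)\frac{n^2\e_0}{\ka_1}\sum_{p>1}\s_k^{pp}\xi_p^2\bigg].\]
For small $\e_0$, this and \eqref{alg3} give \eqref{alg2}.
\end{proof}

\subsection{The estimate on the visible part}
\begin{prop}\label{vis}
Let $u$ be a solution with $t=1$ and data $q$. Let $P\in\D_q$ and $\eta=\la P-X,\nu\ra$. Then $\ka_1\eta^\beta\leq C(n,k,\beta)$ wherever $\eta>0$.
\end{prop}
\begin{proof}
\textbf{Step 1.} We first arrange that a maximum is attained. The set of $\xi$ for which $u-\xi\cdot x$ is bounded below is convex. It lies in the closed unit ball and meets the open ball, and Lorentz transformations act on it projectively. Choose a frame in which $0$ is in its relative interior, and let $W$ be its linear span. Then $u$ depends only on the projection of $x$ to $W$, and it tends to $\infty$ at infinity in $W$. After a translation, $u\geq0$. The functions $\eta$ and $\ka_1$ also depend only on this projection.

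Choose $a>0$ with $P-ae_{n+1}\in\D_q$. Applying \eqref{eta} to this point gives $\eta+a\nu_{n+1}\leq1$. For $0<\e<a$ let
\[\zeta=\eta-\e u.\]
On $\{\zeta\geq0\}$ we have $\zeta\leq1$, $u\leq1/\e$ and $\e\nu_{n+1}\leq1$. So $\ka_1\zeta^\beta$ attains its maximum $M$ on this set. It suffices to bound $M$ independently of $\e$.

We may assume $M>0$. Put $c=\binom nk$ and note that $\ka_k\leq c^{1/k}\leq n$. If $\ka_1\leq n/\e_0$ at the maximum point, we are done. So we assume that Lemma \ref{alg} applies there.

\textbf{Step 2.} Take an orthonormal basis in which the second fundamental form $h_{ij}$ is diagonal at the maximum point. We have $\nabla_{ij}X=h_{ij}\nu$ and $\nabla_i\nu=\sum_jh_{ij}\nabla_jX$. The tensor $h_{ijl}$ is symmetric, and the Gauss equation gives
\[h_{11ii}=h_{ii11}-\ka_1^2\ka_i+\ka_1\ka_i^2.\]
Let $L=\s_k^{ij}\nabla_{ij}$ and $S=\sum_i\s_k^{ii}\ka_i^2$. Since $\s_k$ is constant, $L\eta=S\eta-kc$ and $Lu=kc\,\nu_{n+1}$. Therefore
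\be\label{Lz}
L\zeta\geq S\zeta-2kc.
\ee
Put $\xi_p=h_{pp1}$. Differentiating the equation once gives $\sum_p\s_k^{pp}\xi_p=0$. Differentiating it twice gives
\be\label{Lh}
\sum_i\s_k^{ii}h_{11ii}=-\sum_{p\neq q}\s_k^{pp,qq}\xi_p\xi_q+\sum_{p\neq q}\s_k^{pp,qq}h_{pq1}^2-kc\ka_1^2+S\ka_1.
\ee

\textbf{Step 3.} The smooth function $\psi=M\zeta^{-\beta}$ touches $\ka_1$ from above at the maximum point. Let $m$ be the multiplicity of $\ka_1$ there. Lemma 5 of \cite{BCD}, applied to the tensor $-h$, gives $h_{abi}=\psi_i\delta_{ab}$ for $a,b\leq m$, and
\be\label{bcd}
\psi_{ii}\geq h_{11ii}+2\sum_{p>m}\frac{h_{1pi}^2}{\ka_1-\ka_p}.
\ee
In particular $\xi_1=\psi_1$ and $h_{11p}=\psi_p$. For $1<p\leq m$ we also get $\xi_p=h_{1pp}=0$ and $\psi_p=h_{1p1}=0$.

Multiply \eqref{bcd} by $\s_k^{ii}$, sum over $i$, and keep only the terms $i=1$ and $i=p$ in the last sum. In the second sum of \eqref{Lh}, keep the pairs $\{1,p\}$ with $p>m$. Using $(\ka_1-\ka_p)\s_k^{11,pp}=\s_k^{pp}-\s_k^{11}$ and $\ka_p\geq0$, we obtain
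\[L\psi\geq-\sum_{p\neq q}\s_k^{pp,qq}\xi_p\xi_q+\frac2{\ka_1}\sum_{p>1}\s_k^{pp}\big(\xi_p^2+\psi_p^2\big)-kc\ka_1^2+S\ka_1.\]
By \eqref{alg2} and $1+1/\beta\leq2$,
\[\frac{L\psi}{\psi}\geq\Big(1+\frac1\beta\Big)\sum_i\s_k^{ii}\frac{\psi_i^2}{\psi^2}-kc\ka_1+S.\]
On the other hand, the definition of $\psi$ gives
\[\frac{L\psi}{\psi}=\Big(1+\frac1\beta\Big)\sum_i\s_k^{ii}\frac{\psi_i^2}{\psi^2}-\beta\frac{L\zeta}{\zeta}.\]
The gradient terms cancel. By \eqref{Lz} and \eqref{alg1},
\[\frac{2\beta kc}{\zeta}\geq(\beta+1)S-kc\ka_1\geq\tfrac12(\beta+1-k)c\ka_1.\]
Hence $M\leq\ka_1\zeta\leq4\beta k/(\beta+1-k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $P\in\D_q$ and $X-P$ is future timelike, then $\eta(X)\geq|X-P|$. By Proposition \ref{vis} and scaling,
\be\label{scaled}
\ka_1(X)\leq Ct^{\beta-1}|X-P|^{-\beta}.
\ee
Taking the supremum of $|X-P|$ gives the estimate. The converse is contained in Lemma \ref{roll}.
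\end{proof}

\section{Construction of the approximating sequence}\label{seq}
From now on $2\leq k\leq n$, unless we say otherwise. We use the following theorem of Wang--Xiao \cite{WX1}; see also \cite{Li,RWX}. \emph{For every $\varphi\in C^2(\dS^{n-1})$ there is a solution of \eqref{main} with $t=1$ such that $u(x)-|x|-\varphi(x/|x|)\to0$ as $|x|\to\infty$.} By scaling, the same holds for every $t>0$.

Given boundary data $q$, choose smooth functions $q_j$ that decrease pointwise to $q$. Let $u_{t,j}$ be the solution with data $q_j$. Then $u_{t,j}>V_q$, and by Lemma \ref{comp} the sequence decreases in $j$. So it converges locally uniformly to a convex $1$-Lipschitz function $u_t$. Since $V_q\leq u_t\leq u_{t,j}$ for all $j$, the function $u_t$ has data $q$. Below, $T$ always denotes the cosmological time of $\D_q$.

\begin{prop}\label{limit}
(1) Let $v$ be smooth, convex, entire and spacelike, with $\s_k[v]\geq\binom nkt^{-k}$ and $q_v\leq q$. Then $v\leq u_t\leq u_{t,j}$.

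(2) On the open set $\{u_t>V_q\}$, the function $u_t$ is smooth and spacelike and satisfies \eqref{main}.

(3) Suppose that $T\geq\tau>0$ on $\M_{u_{t,j}}$ for all $j$. Then $u_t$ is a solution with bounded principal curvatures.
\end{prop}
\begin{proof}
Part (1) follows from Lemma \ref{comp}.

For (2), let $X\in\M_{u_t}\cap\D_q$, and choose $P=(p,p_{n+1})\in\D_q$ with $X-P$ future timelike. The compact sets $\{\theta\mid p\cdot\theta+q_j(\theta)\geq p_{n+1}\}$ decrease and have empty intersection. So $P\in\D_{q_j}$ for large $j$.

For points $X'\in\M_{u_{t,j}}$ near $X$, the vector $X'-P$ stays in a compact set of future timelike vectors. Then \eqref{eta} bounds $\nu(X')$ and \eqref{scaled} bounds $\ka_1(X')$, uniformly in $j$. As in Lemma \ref{cpt}, the convergence is smooth near $X$.

In (3), upper semicontinuity gives $T\geq\tau$ on $\M_{u_t}$. So $u_t$ is a solution by (2), and Theorem \ref{thm2} bounds its curvature.
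\end{proof}

\section{Constructions of barrier functions}\label{bar}
Let $I$ be the set of $t>0$ for which there is a solution with data $q$ and bounded principal curvatures. Put $t_*=\inf I$.

\subsection{Parallel hypersurfaces}
\begin{lemm}\label{par}
Let $u$ be a solution with data $q$ and $\ka_1\leq\Lambda$, and let $0<\e<1/\Lambda$. The points $X-\e\nu(X)$ form the graph of a smooth, convex, entire, spacelike function $\lu\leq u$ with bounded principal curvatures. It satisfies
\[\s_k[\lu]\geq\binom nk(t-\e)^{-k},\qquad T\geq\Lambda^{-1}-\e\ \text{ on }\M_{\lu}.\]
\end{lemm}
\begin{proof}
The map $X-\e\nu$ is a spacelike immersion with normal $\nu$ and principal curvatures $\ka_i/(1-\e\ka_i)$. Its metric is complete by Lemma \ref{roll}. The projection to $\R^n$ does not decrease lengths, so it is a covering, and the image is an entire graph. This graph lies in the past of $\M_u$. The bound on $T$ also follows from Lemma \ref{roll}.

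The function $G(r)=\big(\binom nk\s_n(r)/\s_{n-k}(r)\big)^{1/k}$ is concave and $1$-homogeneous on the positive cone, and $G(1,\dots,1)=1$. Hence $G(r_1-\e,\dots,r_n-\e)\leq G(r)-\e$. For $r_i=1/\ka_i$ we have $G(r)=t$, and this is the bound on $\s_k[\lu]$. The case where some $\ka_i$ vanish follows by continuity.
\end{proof}

Let $t\in I$, with $u$ and $\Lambda=\sup\ka_1$ as in the lemma. For $t'\geq t-\e$, Proposition \ref{limit}(1) gives $u_{t',j}\geq\lu$. Since $T$ is nondecreasing towards the future, Proposition \ref{limit}(3) applies to $u_{t'}$. Letting $\e\to1/\Lambda$, we conclude that
\be\label{interval}
I=(t_*,\infty),\qquad t_*\leq t-1/\Lambda,
\ee
and that $u_t$ is a solution with bounded principal curvatures for every $t\in I$.

\subsection{Hyperbolic cylinders}
\begin{lemm}\label{cyl}
If $w_k(q)<\infty$, then $t_*\leq n\,w_k(q)^2$.
\end{lemm}
\begin{proof}
Let $R>w_k(q)$ and $t>nR^2$. Take any frame in which $\inf V_q=0$. After a Euclidean motion of $\R^n$, we have $V_q\geq1$ outside the cylinder $Z=\{|x'|<R\}$, where $x'=(x_1,\dots,x_k)$. Consider
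\[v(x)=\sqrt{R^4+|x'|^2}-\sqrt{R^4+R^2}+1.\]
Then $\frac12\leq v\leq1$ on $\overline Z$, and $\s_k[v]=R^{-2k}>\binom nkt^{-k}$.

In this frame $u_{t,j}$ has finite continuous data, so it tends to $\infty$ at infinity. Also $u_{t,j}>1$ outside $Z$. A negative minimum of $u_{t,j}-v$ on $\overline Z$ would therefore be attained in $Z$, and would give $\s_k[u_{t,j}]\geq\s_k[v]$. This is impossible, so $u_{t,j}\geq\frac12$ on $\R^n$.

Since this holds in every such frame, Lemma \ref{time} gives $T\geq\frac12$ on $\M_{u_{t,j}}$. By Proposition \ref{limit}(3), $t\in I$.
\end{proof}

\subsection{The case $k=2$}\label{tri}
Call $\ell(x)=x\cdot\theta+a$ with $|\theta|=1$ a \emph{null affine function}. By Theorem A of \cite{BSS1}, the intersection of three pairwise nonparallel null future half-spaces in $\R^{2,1}$ is the domain of dependence of a smooth, convex, entire, spacelike surface with any given constant $\s_2>0$.

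Take the product of this surface with $\R^{n-2}$. The isometry group of $\R^{n,1}$ acts transitively on triples $(\ell_1,\ell_2,\ell_3)$ of null affine functions with distinct slopes. So, for $k=2$ and fixed $t$, every such triple has a solution $v$ with
\[V_{q_v}=\max(\ell_1,\ell_2,\ell_3)<v.\]
A convergent sequence of triples is the image of its limit under isometries tending to the identity. Hence the corresponding solutions can be chosen to converge locally uniformly.

\begin{lemm}\label{two}
If $k=2$ and $w_2(q)<\infty$, then $t_*=0$.
\end{lemm}
\begin{proof}
Fix $t>0$ and $R>w_2(q)$. Suppose that the hypothesis of Proposition \ref{limit}(3) fails. Then there are points $X_i\in\M_{u_{t,j_i}}$ with $\tau_i=T(X_i)\to0$. By Lemma \ref{time}, choose frames in which $X_i=(0,\tau_i)$ and $\D_q$ is the open epigraph of a function $V_i$ with $\inf V_i=0$.

For large $i$ the slice $\{V_i<1\}$ contains $0$. After a rotation, $V_i\geq1$ wherever $x_1^2+x_2^2\geq4R^2$. A subsequence of $V_i$ converges locally uniformly to a function $V\geq0$ with the same property, and $V(0)=0$.

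Let $y$ run through a countable dense subset of $\R^n$ containing $0$. For each $y$ choose a null affine function $\ell_{i,y}\leq V_i$ with equality at $y$. Along a diagonal subsequence $\ell_{i,y}\to\ell_y$. Then $\ell_y\leq V$ with equality at $y$, and so $V=\sup_y\ell_y$.

Suppose the $\ell_y$ have at most two slopes. Since $V\geq0$, there are exactly two and they are opposite. Then $V$ vanishes on a hyperplane through $0$. This hyperplane contains a line of the $x_1x_2$-plane, which is a contradiction.

So there are $y,z$ such that $\ell_0,\ell_y,\ell_z$ have distinct slopes. Let $v$ be the solution of this triple, and let $v_i\to v$ be solutions of the triples $(\ell_{i,0},\ell_{i,y},\ell_{i,z})$. Proposition \ref{limit}(1) gives $v_i(0)\leq\tau_i\to0$. But $v(0)>\ell_0(0)=0$.
\end{proof}

\subsection{A supersolution for $k\geq3$}\label{exa}
\begin{lemm}\label{pog}
For $3\leq k\leq n$ there are data with $w_k(q)<\infty$ that have no solution for small $t$.
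\end{lemm}
\begin{proof}
First let $n=k$, and write $x=(x_1,y)$ with $y\in\R^{k-1}$. Choose a smooth, radial, convex function $f(y)$ with $|Df|<1$, such that $f=|y|^4$ near $0$ and $f=\sqrt{1+|y|^2}-b$ for large $|y|$, where $b$ is a constant. Put
\[v=\sqrt{x_1^2+f(y)^2}.\]
This function is convex and $1$-Lipschitz, and its data are $q(\theta)=-b|(\theta_2,\dots,\theta_k)|$. They are Lipschitz, so $w_k(q)<\infty$ by Lemma \ref{zyg} below.

For $y\neq0$ the graph of $v$ is smooth and spacelike. Its principal curvatures are those of the graph of $f$ in $\R^{k-1,1}$, together with $f^{-1}(1-|Df|^2)^{-1/2}$. Hence
\[\s_k[v]=\frac{\det D^2f}{f\,(1-|Df|^2)^{(k+2)/2}}.\]
This is $O(|y|^{2k-6})$ near $y=0$ and tends to $1$ at infinity. So $\s_k[v]\leq C_0$ on $\{y\neq0\}$.

Suppose $u$ is a solution with data $q$ and $t^{-k}>C_0$. Then $u(0)>V_q(0)=0=v(0)$. As in Lemma \ref{comp}, $\limsup_{|x|\to\infty}(u-v)\leq0$, so $u-v$ has a positive maximum. It cannot occur at a point with $y\neq0$, because $\s_k[u]>\s_k[v]$ there. If it occurs at $(x_1,0)$, then $u(x_1,y)-u(x_1,0)\leq f(y)$. This forces $D^2_yu(x_1,0)=0$, and hence $\s_k[u]=0$ at that point. This is a contradiction.

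For $n>k$, take the data whose domain is $\D_q\times\R^{n-k}$. The slices are products, so $w_k$ is still finite. By Lemma \ref{height}, a solution is bounded along the factor $\R^{n-k}$. By convexity it is constant along this factor, and we are back in the case $n=k$.
\end{proof}

\section{The widths of boundary data}\label{wid}
\subsection{Lower bounds for the principal curvatures}
\begin{lemm}\label{john}
$w_j(q)=\infty$ if and only if the slices contain $(n-j+1)$-dimensional discs of arbitrarily large radius.
\end{lemm}
\begin{proof}
A subspace of dimension $n-j+1$ meets $\R^j\times\{0\}$ in at least a line. So $B^j_R\times\R^{n-j}$ contains no such disc of radius larger than $R$.

Conversely, suppose a convex body contains no such disc of radius $r$. Then the $j$ shortest semiaxes of its John ellipsoid are at most $r$. So the body lies in a closed cylinder of radius $nr$ over a $j$-plane. The same holds for any open convex set, by exhaustion.
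\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
Suppose $w_j(q)=\infty$. By Lemma \ref{john} there are frames in which the domain is given by $V_i\geq0$, with $V_i<1$ on the disc of radius $i$ about $0$ in a fixed subspace $W$ of dimension $n-j+1$. Let $u_i$ represent $\M_u$ in these frames. By Lemma \ref{height}, $u_i\geq0$ everywhere and $u_i\leq1+t$ on these discs.

By Lemma \ref{cpt}, a subsequence converges smoothly to a solution that is bounded on $W$, hence constant on $W$. The limit has $\ka_j=0$ at the origin. So $\inf_{\M_u}\ka_j=0$.

Conversely, suppose $\ka_j(X_i)\to0$. Choose frames in which $X_i=0$ and $\nu(X_i)=e_{n+1}$, so that $u_i\geq0$. By Lemma \ref{cpt}, a subsequence converges to a solution $u_\infty$ whose Hessian at $0$ has rank at most $j-1$.

We apply the constant rank theorem of Bian--Guan \cite[Theorem 1.1]{BG}. It concerns smooth convex solutions of an elliptic equation $F(D^2u,Du)=0$ for which $A\mapsto F(A^{-1},p)$ is convex on positive definite matrices, for each $p$. It states that the rank of $D^2u$ is constant and that its kernel is locally constant. Our equation qualifies, because $\s_k(A^{-1})$ is the power $-k$ of the positive concave function $(\s_n/\s_{n-k})^{1/k}(A)$.

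Since $u_\infty(0)=0$ and $Du_\infty(0)=0$, it follows that $u_\infty$ vanishes on a subspace $W$ of dimension $n-j+1$. So $V_i<u_i\leq1$ on discs in $W$ whose radii tend to infinity. By Lemma \ref{height}, $m_i=\inf V_i\geq-t$. Pick $y_i$ with $V_i(y_i)<m_i+\frac12$. The homothety with center $y_i$ and ratio $1/(2t+2)$ maps these discs into the slice $\{V_i<m_i+1\}$, by convexity. Lemma \ref{john} gives $w_j(q)=\infty$.
\end{proof}

\subsection{Zygmund data}
Consider the following condition on $q$: there is a constant $C$ such that, for every $e\in\Hy^n$, some $P\in\R^{n,1}$ satisfies
\be\label{Z}
|q(\theta)+\la P,\hth\ra|\leq-C\la e,\hth\ra\qquad\text{for all }\theta\in\dS^{n-1}.
\ee

\begin{lemm}\label{zyg}
Condition \eqref{Z} holds if and only if $q$ is Zygmund. It implies $w_n(q)<\infty$.
\end{lemm}
\begin{proof}
Write $e=(\theta_0\sinh s,\cosh s)$ with $s\geq0$, and put $r=\exp(-s)$. Then $-\la e,\hth\ra$ is comparable to $r+|\theta-\theta_0|^2/r$. So \eqref{Z} says that, for all $\theta_0\in\dS^{n-1}$ and $0<r\leq1$, there is an affine function $\ell$ on $\R^n$ with
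\be\label{Z2}
|q(\theta)-\ell(\theta)|\leq C\big(r+|\theta-\theta_0|^2/r\big)\qquad\text{on }\dS^{n-1}.
\ee

Let $q$ be Zygmund. For $r\geq1/8$ take $\ell=0$. For smaller $r$, mollify $\tilde q$ at scale $r$ with an even kernel. The result $\tilde q_r$ satisfies $|\tilde q-\tilde q_r|\leq Cr$ and $|D^2\tilde q_r|\leq C/r$ on the sphere. Its first order Taylor polynomial at $\theta_0$ satisfies \eqref{Z2}.

Conversely, assume \eqref{Z2}. The case $r=1$ shows that $q$ is bounded. Hence $|\ell|\leq C/r$ on the sphere, and $|D\ell|\leq C/r$. So $\ell(x/|x|)$ has first and second derivatives bounded by $C/r$ on $\frac12\leq|x|\leq\frac32$. Taking $r=|\theta-\theta_0|^{1/2}$ shows that $q$ is continuous. Taking $\theta_0=x$ and $r=|y|$ bounds the second difference of $\tilde q$ by $C|y|$.

Finally, assume \eqref{Z}. In a frame with origin $P$ and time axis $e$ it reads $|q|\leq C$. Then $|x|-C\leq V_q\leq|x|+C$, and the slice orthogonal to $e$ lies in a ball of radius $2C+1$.
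\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(2)]
It remains to show that $w_n(q)<\infty$ implies \eqref{Z}. By Lemma \ref{cyl} with $k=n$, there is a solution $u$ with data $q$ and bounded principal curvatures. Their product is constant, so $\ka_n\geq\lambda>0$. Since $\M_u$ is complete, its Gauss map is a covering, hence a diffeomorphism onto $\Hy^n$.

Given $e\in\Hy^n$, let $P$ be the point of $\M_u$ with normal $e$. Use a frame with origin $P$ and time axis $e$. Then $u(0)=0$, so $q\leq0$. Fix $\theta$, and let $X(s)\in\M_u$ be the point with normal $\gamma(s)=(\theta\sinh s,\cosh s)$. The function $H(s)=\la X(s),\gamma(s)\ra$ satisfies
\[H(0)=H'(0)=0,\qquad H''-H=\la X',\gamma'\ra\leq1/\lambda.\]
So $H(s)\leq(\cosh s-1)/\lambda$ for $s\geq0$. By convexity, $x\cdot\theta\sinh s-u(x)\cosh s\leq H(s)$ for all $x$. Letting $s\to\infty$ gives $q(\theta)\geq-1/\lambda$. Thus \eqref{Z} holds with $C=1/\lambda$.
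\end{proof}

\subsection{Cones}
\begin{lemm}\label{cone}
Let $q$ be as in Corollary \ref{cor4}, and let $K=\conv(\F)$. Then $w_k(q)<\infty$ if and only if every face of $K$ that meets the open unit ball $B_1$ has dimension at least $k$.
\end{lemm}
\begin{proof}
The function $V_q$ is the support function of $K$. The spacelike support hyperplanes of $\D_q$ are the graphs of $\xi\cdot x$ with $\xi\in K\cap B_1$. Lorentz transformations act projectively on $\overline{B_1}$, so they map faces to faces of the same dimension.

Move $\xi$ to $0$. The slice $\{V_q<1\}$ contains $0$. Let $\pi_W$ be the orthogonal projection onto a $k$-dimensional subspace $W$. By duality, the slice lies in $\{|\pi_Wx|\leq R\}$ if and only if $K\supset W\cap\overline{B_{1/R}}$. So $w_k(q)<\infty$ is equivalent to the following property.

\smallskip
$(*)$ There is $\rho>0$ such that, whenever a point of $K\cap B_1$ is moved to $0$, the image of $K$ contains a $k$-dimensional disc of radius $\rho$ centered at $0$.
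\smallskip

A disc in $K$ that is centered at a point of a face lies in that face. So $(*)$ implies the condition on faces.

We prove the converse for all compact convex $K\subset\overline{B_1}$, by induction on $m=\dim K$, with $\rho$ depending only on $m$ and $n$. Assume $0\in K$, so that $m\geq k$. Let $a$ be a point of the relative boundary of $K$ nearest to $0$. If $|a|\geq\frac12$, then $K$ contains an $m$-dimensional disc of radius $\frac12$ about $0$.

Otherwise $a$ lies in a proper face, which inherits the hypothesis. The boost taking $a$ to $0$ has bounded distortion on $\overline{B_1}$. By induction, this face contains a $k$-dimensional disc centered at $a$ whose radius is bounded below. Since $-a\in K$, the midpoints between $-a$ and the points of this disc form the required disc about $0$.
\end{proof}

\section{Uniqueness and conclusion of the proofs}\label{uni}
\begin{prop}\label{unique}
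If $t>t_*$, then $u_t$ is the only solution with data $q$.
\end{prop}
\begin{proof}
Let $v$ be a solution with data $q$. By Proposition \ref{limit}(1), $v\leq u_t$. Let $\Lambda$ bound the principal curvatures of $u_t$, fix $0<\e<1/\Lambda$, and let $\lu$ be the function that Lemma \ref{par} associates with $u_t$. It suffices to prove $\lu\leq v$, since we can then let $\e\to0$. Suppose that this inequality fails.

\textbf{Step 1.} Let $d>0$ be the supremum of $|X-Y|$ over all $X\in\M_{\lu}$ and $Y\in\M_v$ with $X-Y$ future timelike. Since $|X-Y|\leq T(X)$, Lemma \ref{height} gives $d\leq t$.

Choose $X_i\in\M_{\lu}$ whose Lorentzian distance $d_i$ from $\M_v$ tends to $d$. This distance is attained at a point $Y_i\in\M_v$, and $X_i-Y_i$ is normal to $\M_v$ there. Take frames in which $Y_i=0$ and $X_i=(0,d_i)$, and let $v_i$ and $\lu_i$ represent the two graphs. Then
\[v_i\geq0=v_i(0),\qquad \lu_i\leq v_i+d,\qquad \lu_i(0)=d_i.\]
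By Lemma \ref{height}, $\D_q\subset\{x_{n+1}\geq-t\}$ in these frames. By Lemma \ref{roll}, the normal of $\M_{\lu_i}$ satisfies $(\Lambda^{-1}-\e)\nu_{n+1}\leq\lu_i+t$. So on the unit ball, $|D\lu_i|$ stays away from $1$ and $D^2\lu_i$ is bounded, uniformly in $i$.

\textbf{Step 2.} Fix a small $\rho>0$. The function $v_i-\lu_i+\rho|x|^2$ attains its minimum over the closed unit ball at a point $x_i$ with $\rho|x_i|^2\leq d-d_i$. For large $i$ this is an interior point, and there
\[|Dv_i-D\lu_i|\leq2\rho,\qquad D^2v_i\geq D^2\lu_i-2\rho I.\]
Hence $\ka_p[v_i]\geq\max\{0,\ka_p[\lu_i]-C\rho\}$ at $x_i$ for every $p$, where $C$ does not depend on $i$ or $\rho$. This gives
\[\binom nkt^{-k}\geq\binom nk(t-\e)^{-k}-C'\rho,\]
which is false for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The description of $I$ and the lower bound for $\sup\ka_1$ are \eqref{interval}. Completeness is Lemma \ref{roll}, and uniqueness is Proposition \ref{unique}.

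Suppose that $t_*<\infty$. A solution with $\ka_1\leq\Lambda$ satisfies
\[t^{-k}\leq\ka_1\cdots\ka_k\leq\Lambda^{k-1}\ka_k.\]
So $\inf\ka_k>0$, and $w_k(q)<\infty$ by Theorem \ref{thm3}(1). The rest of part (1) is Lemma \ref{cyl}. Part (2) is Lemma \ref{two}. Part (3) follows from Lemmas \ref{cyl} and \ref{pog}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
The domain $\D_q$ is invariant under dilations, so $t_*$ is either $0$ or $\infty$. Theorem \ref{thm1}(1) and Lemma \ref{cone} decide which.
\end{proof}

\end{document}
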